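\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm-precise}{Theorem 1}
\newtheorem*{cor-col-precise}{Corollary 2}
\newtheorem*{cor-shpp-precise}{Corollary 3}

\DeclareMathOperator{\E}{\mathrm{E}}
\newcommand{\qkSAT}{\ensuremath{(q,k)}\textnormal{-\textsc{SAT}}\xspace}

\title{Testing Satisfiability without Containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blais and Seth proved, by means of a hypergraph container lemma, that $\widetilde{O}(kq^3/\epsilon)$ random variables suffice to $\epsilon$-test the satisfiability of a constraint satisfaction problem of arity $q$ over an alphabet of size $k$.
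We give a short and self-contained proof of their theorem.
It replaces the container procedure with a hybrid argument between a solution of the sample and a fractional assignment that minimizes a single potential function.

The same proof gives the stronger bound $\widetilde{O}(q^2\log^3 k/\epsilon)$.
In particular, $k$-colorability of graphs can be tested with $\widetilde{O}(1/\epsilon)$ sampled vertices for every $k$, which is optimal up to logarithmic factors.
\end{abstract}

\section{Introduction}

If every assignment falsifies many constraints of a constraint satisfaction problem (CSP), then a small random set of its variables is likely to be unsatisfiable already.
The obstacle to proving this is that $s$ variables over an alphabet of size $k$ have $k^s$ assignments, too many for a union bound.
The \emph{container method} gets around the obstacle by extracting a short fingerprint from each solution of the sample, and showing that the fingerprint determines a large set of variables that the sample must avoid.

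Blais and Seth introduced this method to the study of graph property testers~\cite{BS23} and then extended it to CSPs of arbitrary arity~\cite{BS24}.
The extension takes considerable work.
The CSP is encoded as a hypergraph, fingerprints are chosen by two nested greedy loops, degrees in the containers are bounded by induction on the uniformity, and an assignment is then reassembled from the layers between successive containers.

Is this structure needed?
We show that it is not, and that a direct argument also gives a better bound.

\subsection{Results}

\paragraph{Testing satisfiability.}
An instance of \qkSAT has $n$ variables over an alphabet of size $k$, with constraints on $q$ variables each.
It is $\epsilon$-far from satisfiable if every assignment falsifies at least $\epsilon\binom{n}{q}$ constraints.
The canonical tester picks a random set of variables and checks whether the constraints inside that set can be satisfied.

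\begin{theorem}
\label{thm:sat}
The canonical tester $\epsilon$-tests \qkSAT with $\widetilde{O}\big(\frac{q^2\log^3 k}{\epsilon}\big)$ sampled variables, and hence with $\widetilde{O}\big(\frac{kq^3}{\epsilon}\big)$ sampled variables.\footnote{In the introduction $k\ge2$, and $\widetilde{O}(\cdot)$ suppresses factors polylogarithmic in its argument. Section~\ref{sect:proof} gives the exact bound, which implies the bound of~\cite{BS24} including its logarithmic factors.}
\end{theorem}

The second bound is Theorem~1 of~\cite{BS24}.
It followed bounds of roughly $2^{k^{2q}}/\epsilon^2$ by Alon and Shapira~\cite{AS03} and $k^{3q}/\epsilon$ by Sohler~\cite{Soh12}.
More recently, Bernasconi, Castiglioni, Celli, Farina, and Malavolta~\cite{BCC26} obtained the incomparable bound $\widetilde{O}(q^{12}\log^2 k/\epsilon^7)$, with distance normalized by $n^q$.
To our knowledge, Theorem~\ref{thm:sat} is the first bound that is both nearly linear in $1/\epsilon$ and polylogarithmic in $k$.
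(The paper~\cite{BS24} also has a separate result on the query complexity of testing independent sets, which we do not consider.)

\paragraph{Testing colorability and partition properties.}
The two applications given in~\cite{BS24} inherit the improvement.

\begin{corollary}
\label{cor:col}
Sampling $\widetilde{O}\big(\frac{q^2\log^3 k}{\epsilon}\big)$ vertices suffices to $\epsilon$-test $k$-colorability of $q$-uniform hypergraphs.
For graphs, $\widetilde{O}(1/\epsilon)$ vertices suffice, uniformly in $k$.
\end{corollary}

For graphs, Alon and Krivelevich~\cite{AK02} proved an upper bound of $\widetilde{O}(k/\epsilon^2)$ and a lower bound of $\Omega(1/\epsilon)$.
The container bound $O(\frac{k}{\epsilon}\log^2\frac1\epsilon)$ of~\cite{BS23} was refined to $O(\frac{k}{\epsilon}\log\frac1\epsilon)$ by Kushnir and Shapira~\cite{KS26}, and to $O(\frac{k}{\epsilon}\log k)$ by Xu~\cite{Xu26}.
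Both refinements use container-style arguments for graphs.
Kushnir and Shapira also proved a lower bound of $\Omega(\frac{\log k}{\epsilon})$ and conjectured that it is tight.
Corollary~\ref{cor:col} comes within polylogarithmic factors of their conjecture but does not settle it, and for constant $k$ the bound of Xu remains better.

\begin{corollary}
\label{cor:shpp}
Sampling $\widetilde{O}\big(\frac{\log^3 k}{\epsilon}\big)$ vertices suffices to $\epsilon$-test any semi-homogeneous graph partition property with $k$ parts.
\end{corollary}

These properties were studied by Nakar and Ron~\cite{NR18}.
The bound for them in~\cite{BS24} is $\widetilde{O}(k/\epsilon)$.

\subsection{Techniques: A Hybrid Lemma and a Sampling Lemma}

\paragraph{A hybrid lemma.}
Suppose that the CSP is far from satisfiable but the sample has a solution.
A list of $m$ variable--value pairs drawn from that solution never falsifies a constraint.
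A list drawn from an assignment to all of the variables does so with probability $\Omega(\epsilon)$.
Passing from the first list to the second, one entry at a time, produces a random hybrid list $R$ that distinguishes the two kinds of pairs.

Define the \emph{cost} of a variable to be the probability that $R$ rules out its safest value.
We would like the global assignment to use these safest values, although $R$ itself depends on that assignment.
Minimizing a potential function resolves the circularity.
The result is Lemma~\ref{lem:hybrid}: \emph{in a satisfiable sample, the sampled variables are much cheaper than the average variable.}

\paragraph{A sampling lemma.}
Lemma~\ref{lem:sampling} says that \emph{in expectation, the sampled variables are not much cheaper than the average variable.}
The reason is that $t$ copies of $R$ rule out all the values of a variable roughly when its cost exceeds $1/t$.
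Once the variables in these lists are fixed, there are at most $k^{tm}$ possibilities for the set of such variables, and a random sample cannot avoid any large one.
Together, the two lemmas show that satisfiable samples are rare.

The sampling lemma loses a polylogarithmic factor $c$.
To keep this loss from compounding over the steps of the hybrid, we replace each pair drawn from the global assignment by a blank with probability $1-1/c$.
The only price is that the lists have length $2cq$ instead of $q$.

\paragraph{Sources of the ideas.}
Variables with no remaining value are central to the arguments of~\cite{AK02,AS03,Soh12}.
Weighing the number of such variables against the length of their description, at all scales at once, is the idea behind the container lemmas of~\cite{BS23,BS24}; Section~\ref{sect:sampling} is a randomized form of it.
Best responses to a small sample, analyzed by a hybrid argument and an enumeration of the sample's values, go back to Goldreich, Goldwasser, and Ron~\cite{GGR98}; see also~\cite{MS08,BHHS11,BCC26}.
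Our fractional assignment plays the role of a dense model for the solution of the sample, in the spirit of~\cite{RTTV08}.
Optimizing a reweighted objective for the sake of its optimality condition is the idea of non-oblivious local search~\cite{KMSV98}.
Our contribution is the potential and the diluted hybrid that tie these ideas together.
The proof uses no result from any of these works.

\section{Preliminaries}
\label{sect:prelim}

\paragraph{Testing satisfiability.}
Let $\phi$ be a CSP on a set $V$ of $n$ variables with values in $[k]=\{1,\dots,k\}$.
Each constraint is a predicate on $q$ distinct variables and, as in~\cite{BS24}, each set of $q$ variables carries at most one constraint.
For $0<\epsilon\le1$, we call $\phi$ \emph{$\epsilon$-far} from satisfiable if it cannot be made satisfiable by deleting fewer than $\epsilon\binom{n}{q}$ constraints.
Equivalently, every assignment falsifies at least that many constraints.

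For a set or sequence $S$ of variables, $\phi[S]$ consists of the constraints that involve only variables of $S$.
The \emph{canonical tester} with sample size $s$ draws a uniformly random set $S$ of $\min(s,n)$ variables and accepts exactly when $\phi[S]$ is satisfiable.
It accepts every satisfiable CSP.
It is an \emph{$\epsilon$-tester} if it accepts each $\epsilon$-far CSP with probability at most $1/3$.

\paragraph{Testing graph and hypergraph properties.}
A $q$-uniform hypergraph is $\epsilon$-far from a property if at least $\epsilon\binom{n}{q}$ edges must be changed to obtain the property.
(For graphs it is common to require $\epsilon n^2$ changes. That is a stronger hypothesis, so our bounds apply to it too.)
A hypergraph is \emph{$k$-colorable} if its vertices can be given $k$ colors with no monochromatic edge.
A \emph{semi-homogeneous partition property} with $k$ parts labels each unordered pair $\{i,j\}$ from $[k]$, allowing $i=j$, as \emph{complete}, \emph{empty}, or \emph{free}.
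A graph has the property if its vertices can be split into parts $V_1,\dots,V_k$ so that distinct $u\in V_i$ and $v\in V_j$ are adjacent whenever $\{i,j\}$ is complete and non-adjacent whenever it is empty.

\paragraph{Lists and fractional assignments.}
A \emph{literal} is a pair $(v,a)\in V\times[k]$, and a \emph{list} is a finite sequence of literals and blanks.
A list is \emph{bad} if some $q$ of its literals, on distinct variables, falsify a constraint of $\phi$.
Badness does not depend on the order of the entries and is preserved when entries are added.
A list $R$ \emph{blocks} $y$ if $R$ is not bad but the extended list $(R,y)$ is.
Thus a blank is never blocked, and for random $R$ and $y$,
\begin{equation}
\label{eq:block}
\Pr[(R,y)\text{ is bad}]=\Pr[R\text{ is bad}]+\Pr[R\text{ blocks }y].
\end{equation}
A \emph{fractional assignment} is a probability distribution on literals $(v,a)$ under which $v$ is uniform in $V$.
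The fractional assignments form a compact convex set.

\section{Satisfiability Testing}
\label{sect:sat}

We first define the costs associated with a sample and record two basic properties.
We then prove the hybrid lemma and the sampling lemma, and compare them to obtain Theorem~\ref{thm:sat}.
The parameters are
\[
L=1+\ln k,\qquad
\delta=\frac{\epsilon}{48q},\qquad
c=\Big\lceil 8L\ln\frac1\delta\Big\rceil,\qquad
m=2cq,\qquad
s=\Big\lceil\frac{24m^2L}{\epsilon}\Big\rceil.
\]
Through Section~\ref{sect:sampling}, we assume that $\phi$ is $\epsilon$-far from satisfiable and that $n>s$, so in particular $n\ge q^2$.
The sample $S=(v_1,\dots,v_s)$ consists of independent uniformly random variables from $V$.

\subsection{Cost Procedure}
\label{sect:procedure}

A \emph{diluted draw} from a fractional assignment $\nu$ is a draw from $\nu$ with probability $1/c$ and a blank otherwise.
Given a sample $S$ for which $\phi[S]$ is satisfiable, we do the following, breaking ties by any fixed rule.

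\begin{enumerate}
\item Take a satisfying assignment $\sigma$ of $\phi[S]$.
Let $\mu$ be the distribution of the literal $(v_i,\sigma(v_i))$ for a uniform index $i\in[s]$.

\item For a fractional assignment $\nu$ and $0\le j\le m$, let $B_j(\nu)$ be the probability that $j$ diluted draws from $\nu$ and $m-j$ draws from $\mu$, all independent, form a bad list.
Fix a $\nu$ that minimizes the polynomial
\[
\Phi(\nu)=\sum_{j=1}^m\frac{B_j(\nu)}{j}.
\]

\item Let $R$ be the random list obtained by choosing $j\in[m]$ uniformly and then making, independently, $j-1$ diluted draws from $\nu$ and $m-j$ draws from $\mu$.
Define
\[
D(v,a)=\Pr[R\text{ blocks }(v,a)]
\qquad\text{and}\qquad
\ell(v)=\min_{a\in[k]}D(v,a).
\]
\end{enumerate}

We call $\ell(v)$ the \emph{cost} of $v$.
If $\phi[S]$ is not satisfiable, we set all costs to $0$.
In either case, the two averages to be compared are
\[
\ell_V=\frac1n\sum_{v\in V}\ell(v)
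\qquad\text{and}\qquad
\ell_S=\frac1s\sum_{i=1}^s\ell(v_i).
\]
We write $D_j$ for the blocking probability conditioned on the choice of $j$, so that $D=\frac1m\sum_{j=1}^m D_j$.
For a distribution $\pi$ on literals, $D(\pi)$ and $D_j(\pi)$ denote averages under $\pi$.

\subsection{Basic Properties}

Here and in Section~\ref{sect:hybrid}, $S$ is a fixed sample for which $\phi[S]$ is satisfiable.
The first property separates the two ends of the hybrid.

\begin{proposition}
\label{prop:ends}
$B_0(\nu)=0$ and $B_m(\nu)\ge\epsilon/4$.
\end{proposition}

\begin{proof}
Draws from $\mu$ agree with $\sigma$, so they never form a bad list.

The number of literals among $m$ diluted draws has mean $2q$ and variance at most $2q$.
By Chebyshev's inequality, it is less than $q$ with probability at most $2q/(q+1)^2\le\frac12$.
Given that it is at least $q$, the first $q$ literals are independent draws from $\nu$, and their variables are distinct with probability at least $1-\binom q2/n\ge\frac12$.
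Given that too, they are distributed as the restriction to a uniform $q$-set of a random assignment to $V$, in which each $v$ independently takes the value $a$ with probability $n\,\nu(v,a)$.
Since $\phi$ is $\epsilon$-far from satisfiable, they falsify a constraint with probability at least $\epsilon$.
\end{proof}

The second property is that $\nu$ uses only the safest values.
It is the reason for the weights $1/j$.

\begin{proposition}
\label{prop:best}
$D(\nu)\le\ell_V$.
\end{proposition}

\begin{proof}
Let $\nu^*$ be the fractional assignment that gives each $v$ a value minimizing $D(v,\cdot)$, so that $D(\nu^*)=\ell_V$.
Put $\nu_\theta=(1-\theta)\nu+\theta\nu^*$ for $0\le\theta\le1$.
The probability $B_j$ is linear in the distribution of each of its $j$ diluted draws, and symmetric in these draws.
By the product rule and~\eqref{eq:block},
\[
\frac{d}{d\theta}B_j(\nu_\theta)\Big|_{\theta=0}=j\cdot\frac{D_j(\nu^*)-D_j(\nu)}{c}.
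\]
Dividing by $j$ and summing shows that $\Phi(\nu_\theta)$ has derivative $\frac mc\big(D(\nu^*)-D(\nu)\big)$ at $\theta=0$.
This is nonnegative because $\nu$ minimizes $\Phi$.
\end{proof}

\subsection{Hybrid Lemma}
\label{sect:hybrid}

\begin{lemma}[Hybrid Lemma]
\label{lem:hybrid}
If $\phi[S]$ is satisfiable, then $\displaystyle\frac{\ell_V}{c}-\ell_S\ge\frac{\epsilon}{4m}$.
\end{lemma}

\begin{proof}
Take $j-1$ diluted draws from $\nu$ and $m-j$ draws from $\mu$.
One more diluted draw gives the list that defines $B_j(\nu)$, and one more draw from $\mu$ gives the list that defines $B_{j-1}(\nu)$.
So by~\eqref{eq:block},
\[
B_j(\nu)-B_{j-1}(\nu)=\frac{D_j(\nu)}{c}-D_j(\mu).
\]
Summing over $j\in[m]$ and using Proposition~\ref{prop:ends},
\[
\frac\epsilon4\le B_m(\nu)-B_0(\nu)=m\Big(\frac{D(\nu)}{c}-D(\mu)\Big).
\]
Now $D(\nu)\le\ell_V$ by Proposition~\ref{prop:best}, and $D(\mu)\ge\ell_S$ because $D(v_i,\sigma(v_i))\ge\ell(v_i)$ for every $i$.
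\end{proof}

\subsection{Sampling Lemma}
\label{sect:sampling}

The sample $S$ is now random again.
Fix an integer $t\ge1$.
Given $S$ with $\phi[S]$ satisfiable, draw $t$ independent copies of $R$, and let $U$ be the set of variables $v$ such that each of the $k$ literals $(v,a)$ is blocked by at least one copy.
If $\phi[S]$ is not satisfiable, let $U=\emptyset$.
For $W\subseteq V$, let $X(W)$ count the indices $i\in[s]$ with $v_i\in W$.

Although $U$ depends on $S$, the sample still contains nearly half of its fair share of $U$.

\begin{proposition}
\label{prop:share}
$\displaystyle\E\Big[\frac{|U|}{2n}-\frac{X(U)}{s}\Big]\le\frac{tmL}{s}$.
\end{proposition}

\begin{proof}
We generate the $t$ lists in two stages.
The first stage chooses $j$ for each list, decides which diluted draws are blank, picks a uniform variable for every other diluted draw, and picks a uniform index $i\in[s]$ for every draw from $\mu$.
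All fractional assignments have the same distribution on variables, so this stage can be run independently of $S$.
The second stage, run only if $\phi[S]$ is satisfiable, fills in the values according to $\nu$ and $\sigma$.

Condition on the first stage, and on $v_i$ for each index $i$ that it picked.
All variables in the lists are now fixed, and at most $tm$ values remain to be filled in.
Since $U$ is a function of the lists or else is empty, it belongs to a fixed family $\mathcal U$ of at most $k^{tm}+1$ sets.
Meanwhile, at least $s-tm$ entries of $S$ are still independent and uniform.

Let $W\in\mathcal U$ have density $w=|W|/n$.
Each of those entries contributes a factor $1-(1-\frac1e)w\le e^{-w/2}$ to $\E e^{-X(W)}$, so $\E e^{sw/2-X(W)}\le e^{tm/2}$.
Summing over $\mathcal U$ and using $tm\ge2$,
\[
\E\exp\Big(\frac{s|U|}{2n}-X(U)\Big)\le(k^{tm}+1)\,e^{tm/2}\le e^{tmL}.
\]
Remove the conditioning, apply Jensen's inequality, and divide by $s$.
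\end{proof}

\begin{lemma}[Sampling Lemma]
\label{lem:sampling}
$\displaystyle\E\Big[\frac{\ell_V}{c}-\ell_S\Big]\le\frac{\delta}{c}+\frac{mL}{s}$.
\end{lemma}

\begin{proof}
Let $A=\E[\ell_S]+mL/s$.
Fix $x\in(0,1]$ and define $U$ with $t=\lceil L/x\rceil\le 2L/x$.
For every $S$ and every $v\in V$, a union bound over the $t$ lists, applied to the safest value of $v$, gives
\[
\Pr[v\in U\mid S]\le t\,\ell(v).
\]
Hence $\E[X(U)]/s\le t\E[\ell_S]$, and Proposition~\ref{prop:share} yields $\E|U|/n\le2tA$.
On the other hand, if $\ell(v)\ge x$, then a union bound over the $k$ values of $v$ gives
\[
\Pr[v\notin U\mid S]\le k(1-x)^t\le ke^{-L}<\tfrac12.
\]
So for a uniform $v\in V$ independent of $S$,
\[
\Pr[\ell(v)\ge x]\le\frac{2\E|U|}{n}\le4tA\le\frac{8LA}{x}.
\]
Integrating over $x$,
\[
\E[\ell_V]=\int_0^1\Pr[\ell(v)\ge x]\,dx\le\delta+8LA\ln\frac1\delta\le\delta+cA,
\]
which is the claim after dividing by $c$.
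\end{proof}

\subsection{Proof of Theorem~\ref{thm:sat}}
\label{sect:proof}

\begin{thm-precise}[Precise formulation]
For all integers $q,k\ge1$ and all $0<\epsilon\le1$, the canonical tester is an $\epsilon$-tester for \qkSAT with sample size
\[
s=O\Big(\frac{q^2}{\epsilon}\,\ln^3(2k)\,\ln^2\frac{2q}{\epsilon}\Big).
\]
For $k\ge2$, this is $O\big(\frac{kq^3}{\epsilon}\ln^2\frac{kq}{\epsilon}\big)$.
\end{thm-precise}

\begin{proof}
The value of $s$ fixed at the start of Section~\ref{sect:sat} has the stated order, and the last sentence holds because $\ln^3(2k)=O(k)$.

Let $\phi$ be $\epsilon$-far from satisfiable.
If $n\le s$, the tester sees all of $\phi$ and rejects.
Otherwise, let $p$ be the probability that $\phi[S]$ is satisfiable, where $S$ consists of $s$ independent uniform variables.
The quantity $\ell_V/c-\ell_S$ is at least $\epsilon/(4m)$ when $\phi[S]$ is satisfiable, by Lemma~\ref{lem:hybrid}, and it is $0$ otherwise.
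Lemma~\ref{lem:sampling} therefore gives $p\cdot\frac{\epsilon}{4m}\le\frac\delta c+\frac{mL}{s}$, that is,
\[
p\le\frac{8q\delta}{\epsilon}+\frac{4m^2L}{\epsilon s}\le\frac16+\frac16=\frac13.
\]
Finally, adding uniformly random new variables to $S$ until it has $s$ distinct ones produces a uniform $s$-subset of $V$.
Doing so cannot make an unsatisfiable sample satisfiable, so the tester accepts with probability at most $p$.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:col} and~\ref{cor:shpp}}

We use the same reductions as~\cite{BS24}.
In both, the variables are the vertices, and $\phi[S]$ can be read off from the subgraph or subhypergraph induced by $S$.

\begin{cor-col-precise}[Precise formulation]
There is a one-sided $\epsilon$-tester for $k$-colorability of $q$-uniform hypergraphs that samples $O\big(\frac{q^2}{\epsilon}\ln^3(2k)\ln^2\frac{2q}{\epsilon}\big)$ vertices.
For graphs, $O\big(\frac1\epsilon\ln^5\frac2\epsilon\big)$ vertices suffice for every $k$.
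\end{cor-col-precise}

\begin{proof}
For each edge, add the constraint that its vertices do not all take the same value.
Deleting a constraint corresponds to deleting an edge, so satisfiability and distance are both preserved, and Theorem~\ref{thm:sat} applies.
In a graph, a random $k$-coloring makes a $1/k$ fraction of the edges monochromatic in expectation.
So $\epsilon$-far graphs exist only when $k\le1/\epsilon$, and then $\ln(2k)\le\ln(2/\epsilon)$.
\end{proof}

\begin{cor-shpp-precise}[Precise formulation]
Every semi-homogeneous partition property with $k$ parts has a one-sided $\epsilon$-tester that samples $O\big(\frac1\epsilon\ln^3(2k)\ln^2\frac2\epsilon\big)$ vertices.
\end{cor-shpp-precise}

\begin{proof}
Put one constraint on each pair of vertices.
On an adjacent pair, it forbids the values $i,j$ for which $\{i,j\}$ is labeled empty.
On a non-adjacent pair, it forbids those for which $\{i,j\}$ is labeled complete.
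This CSP is satisfiable exactly when the graph has the property.
Given any assignment, flipping the adjacency of the pairs with falsified constraints yields a graph with the property.
Hence an $\epsilon$-far graph gives an $\epsilon$-far CSP, and we apply Theorem~\ref{thm:sat} with $q=2$.
\end{proof}

\begin{thebibliography}{KMSV98}

\bibitem[AK02]{AK02}
Noga Alon and Michael Krivelevich.
\newblock Testing $k$-colorability.
\newblock {\em SIAM Journal on Discrete Mathematics}, 15(2):211--227, 2002.

\bibitem[AS03]{AS03}
Noga Alon and Asaf Shapira.
\newblock Testing satisfiability.
\newblock {\em Journal of Algorithms}, 47(2):87--103, 2003.

\bibitem[BCC+26]{BCC26}
Martino Bernasconi, Matteo Castiglioni, Andrea Celli, Gabriele Farina, and Giulio Malavolta.
\newblock A subsampling theorem for constraint satisfaction problems with large arity.
\newblock arXiv:2608.00203, 2026.

\bibitem[BHHS11]{BHHS11}
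Boaz Barak, Moritz Hardt, Thomas Holenstein, and David Steurer.
\newblock Subsampling mathematical relaxations and average-case complexity.
\newblock In {\em SODA}, 2011.

\bibitem[BS23]{BS23}
Eric Blais and Cameron Seth.
\newblock Testing graph properties with the container method.
\newblock In {\em FOCS}, 2023.

\bibitem[BS24]{BS24}
Eric Blais and Cameron Seth.
\newblock New graph and hypergraph container lemmas with applications in property testing.
\newblock arXiv:2403.18777, 2024.

\bibitem[GGR98]{GGR98}
Oded Goldreich, Shafi Goldwasser, and Dana Ron.
\newblock Property testing and its connection to learning and approximation.
\newblock {\em Journal of the ACM}, 45(4):653--750, 1998.

\bibitem[KMSV98]{KMSV98}
Sanjeev Khanna, Rajeev Motwani, Madhu Sudan, and Umesh Vazirani.
\newblock On syntactic versus computational views of approximability.
\newblock {\em SIAM Journal on Computing}, 28(1):164--191, 1998.

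\bibitem[KS26]{KS26}
N.~Kushnir and A.~Shapira.
\newblock In {\em APPROX/RANDOM 2026}, LIPIcs, Article~35.
\newblock doi:10.4230/LIPIcs.APPROX/RANDOM.2026.35.

\bibitem[MS08]{MS08}
Claire Mathieu and Warren Schudy.
\newblock Yet another algorithm for dense max cut: go greedy.
\newblock In {\em SODA}, 2008.

\bibitem[NR18]{NR18}
Yonatan Nakar and Dana Ron.
\newblock On the testability of graph partition properties.
\newblock In {\em APPROX/RANDOM}, 2018.

\bibitem[RTTV08]{RTTV08}
Omer Reingold, Luca Trevisan, Madhur Tulsiani, and Salil Vadhan.
\newblock Dense subsets of pseudorandom sets.
\newblock In {\em FOCS}, 2008.

\bibitem[Soh12]{Soh12}
Christian Sohler.
\newblock Almost optimal canonical property testers for satisfiability.
\newblock In {\em FOCS}, pages 541--550, 2012.

\bibitem[Xu26]{Xu26}
Bangjie Xu.
\newblock An improved bound for testing $k$-colorability.
\newblock arXiv:2610.31489, 2026.

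\end{thebibliography}

\end{document}
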